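\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\GA}{{\rm GA}}
\newcommand{\BA}{{\rm BA}}
\newcommand{\SA}{{\rm SA}}
\newcommand{\PA}{{\rm PA}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SLIN}{{\rm SLIN}}
\newcommand{\Af}{{\rm Aff}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The sharp length bound for normally co-tame automorphisms of affine three-space}
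\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lewis proved that, in characteristic zero, the normal closure of a nontrivial $4$-triangular special automorphism of $\A^n$ contains the special linear group. We extend this to all infinite fields, and allow three of the four factors to be arbitrary parabolic automorphisms. We then show that the number four cannot be increased: over any field of characteristic zero there is a nontrivial $5$-triangular special automorphism of $\A^3$ whose normal closure, taken in the full special automorphism group, contains no nontrivial triangular automorphism.
\end{abstract}

\section{Introduction}

Let $\K$ be a field, let $n\geq 2$, and let $\GA_n(\K)$ be the group of polynomial automorphisms of $\A^n$. The following subgroups will concern us:
\begin{itemize}
\item the translations $\Tr_n(\K)$ and the affine group $\Af_n(\K)$;
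\item the triangular group $\BA_n(\K)$, which preserves every ring $\K[x_1,\ldots,x_i]$;
\item the parabolic group $\PA_n(\K)$, which preserves $\K[x_1,\ldots,x_{n-1}]$;
\item the group $\SA_n(\K)$ of automorphisms with Jacobian determinant one;
\item the normal closure $\SLIN_n(\K)$ of $\SL_n(\K)$ in $\SA_n(\K)$.
\end{itemize}
When $\K$ is infinite, $\SLIN_n(\K)$ contains every tame special automorphism \cite[Theorem 9]{Lewis}. We ask how complicated an automorphism must be before its normal closure can miss part of this group. Our terminology is taken from \cite{Lewis}.

\begin{definition}
An automorphism is {\em $m$-triangular} if it equals $\alpha_0\tau_1\alpha_1\cdots\tau_m\alpha_m$ with the $\alpha_i$ affine and the $\tau_i$ triangular. An element $\phi\in\SA_n(\K)$ is {\em normally co-tame} if its normal closure $N(\phi)$ in $\SA_n(\K)$ contains $\SLIN_n(\K)$.
\end{definition}

In the plane, Danilov \cite{Danilov} found proper normal subgroups by small cancellation theory. Furter and Lamy \cite{FL} showed that nontrivial $4$-triangular elements of $\SA_2(\mathbb C)$ are normally co-tame, and that generic $m$-triangular ones are not when $m\geq7$. Lewis \cite{Lewis} carried the first statement over to every dimension, in characteristic zero.

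In dimension three, Lamy and Przytycki \cite{LP} produced longer automorphisms with proper normal closure in the {\em tame} special group. As Lewis points out, this does not decide whether they are normally co-tame, since one may also conjugate by wild automorphisms. Closed subgroups give no obstruction either: Blanc \cite{Blanc} proved that over an infinite field every nontrivial closed normal subgroup of $\SA_n(\K)$ contains $\SLIN_n(\K)$.

We determine the exact range of Lewis's theorem in dimension three.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\K$ have characteristic zero. The nontrivial $m$-triangular elements of $\SA_3(\K)$ are all normally co-tame if and only if $m\leq4$. More precisely, there is a $5$-triangular $\phi\in\SA_3(\K)$, with rational coefficients, such that $\phi\neq\id$ and $N(\phi)\cap\PA_3(\K)=\{\id\}$.
\end{theorem}

We also strengthen the positive statement in every dimension.

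\begin{theorem}\label{thm:four}
Let $\K$ be an infinite field and $n\geq2$. Let $\phi=\alpha_0\pi_1\alpha_1\cdots\pi_4\alpha_4$ be a nontrivial element of $\SA_n(\K)$, where the $\alpha_i$ are affine, the $\pi_i$ are parabolic, and at least one $\pi_i$ is triangular. Then $\phi$ is normally co-tame.
\end{theorem}

The hypothesis on the field is necessary, since $(x_1,\ldots,x_{n-1},x_n+x_1^q-x_1)$ acts trivially on $\mathbb F_q^n$ (cf.\ \cite{Blanc}). We prove optimality of the number four only for $n=3$ in characteristic zero; see Question \ref{q}.

Our proof of Theorem \ref{thm:main} needs no generators for $\SA_3(\K)$. In Section \ref{sec:graph} we use resultants to make this group act on a projection complex in the sense of Bestvina, Bromberg and Fujiwara \cite{BBF}. In Section \ref{sec:thin} we find triangular automorphisms that turn through large, independent angles in this complex. Section \ref{sec:main} concludes with a curvature count on a spherical diagram, following the general strategy of \cite{Danilov,FL}.

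\section{Preliminaries}

We regard $(f_1,\ldots,f_n)$ as the algebra automorphism $x_i\mapsto f_i$, acting on the left. This reverses the products of \cite{Lewis}, which affects none of our statements. We write $\epsilon_f=(x_1,\ldots,x_{n-1},x_n+f)$. In characteristic zero the next lemma is in \cite{Lewis}.

\begin{lemma}\label{lem:parabolic}
Let $\K$ be infinite. A normal subgroup $N$ of $\SA_n(\K)$ that meets a $\GA_n(\K)$-conjugate of $\PA_n(\K)$ nontrivially contains $\SLIN_n(\K)$.
\end{lemma}
\begin{proof}
As $\GA_n(\K)=\SA_n(\K)\PA_n(\K)$, there is a nontrivial $\pi\in N\cap\PA_n(\K)$. If $\pi(x_n)=cx_n+r$, then $\pi\epsilon_f\pi^{-1}=\epsilon_{\pi(f)/c}$. So either $\pi=\epsilon_r$, or some commutator $[\pi,\epsilon_f]$ is nontrivial. In both cases $N$ contains some $\epsilon_f$ with $f\neq0$. Since $\K$ is infinite, a nonconstant $f$ is moved by some translation, and the commutator with it lowers $\deg f$. Hence $N$ contains a nontrivial translation, and therefore all translations. By \cite[Theorem 6]{Lewis}, their normal closure is $\SLIN_n(\K)$.
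\end{proof}

From here to the end of Section \ref{sec:thin}, $\K$ is algebraically closed of characteristic zero, $\cO=\K[x_1,x_2,x_3]$, and $G=\SA_3(\K)$.
\begin{itemize}
\item A {\em degree function} $w$ is the negative of a real valuation trivial on $\K^*$. We put $w^+=\max(w,0)$. We extend $w$ to algebraic extensions when needed, and to polynomials in an auxiliary variable $t$ by taking the maximum over the coefficients.
\item $\Y$ is the set of rings $R=\K[y,z]$, where $(y,z,x)$ is a coordinate system of $\cO$. The group $G$ acts transitively on $\Y$. The degree in $x$ depends only on $R$, and is denoted $\delta_R$. No member of $\Y$ contains another, since each is algebraically closed in $\cO$.
\item If $R=\K[y,z]$, we call $y$ a {\em variable} of $R$ and $\K[y]$ a {\em pencil}. The degree in $z$ depends only on the pencil, and is denoted $\delta_y$.
\end{itemize}

We use three known theorems. The first is that of Jung and van der Kulk \cite{Jung,vdK}: joining each affine equivalence class of coordinate systems of $\K[y,z]$ to the pencils of its linear forms gives a tree. The second is Kawamata--Viehweg vanishing \cite[Theorem 9.1.18]{Laz}: if $B$ is a nef and big $\Q$-divisor with simple normal crossing support on a smooth projective variety $X$, then $H^i(X,K_X+\lceil B\rceil)=0$ for $i>0$. The third is due to Bestvina, Bromberg, Fujiwara and Sisto.

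\begin{theorem}[\cite{BBFS}]\label{thm:bbfs}
Suppose we are given, $G$-equivariantly, a metric space for each $R\in\Y$ and a nonempty subset $\pi_R(S)$ of it for each $S\neq R$. Let $d_R(S,T)$ be the diameter of $\pi_R(S)\cup\pi_R(T)$. Assume that $d_R(S,S)\leq4$, that $d_R(S,T)>4$ implies $d_S(R,T)\leq4$, and that for given $S,T$ only finitely many $R$ have $d_R(S,T)>4$. Then there is a $G$-invariant simplicial graph $\Gamma$ on $\Y$ with the following properties.
\begin{enumerate}
\item Distinct $S,T$ are adjacent if $d_R(S,T)\leq84$ for all $R\neq S,T$, and only if $d_R(S,T)\leq100$ for all such $R$.
\item Any two vertices are joined by a {\em standard path}, chosen equivariantly and symmetrically. Edges, and subpaths of standard paths, are standard.
\item Each side of a triangle of standard paths has at most two vertices lying on neither of the other sides.
\end{enumerate}
\end{theorem}

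This combines Theorem 4.1, Proposition 2.3, Corollary 2.5 and Lemmas 3.1 and 3.6 of \cite{BBFS}, with their constants $\theta=4$ and $K=92$.

\section{The graph $\Gamma$}\label{sec:graph}

The goal of this section is to verify the hypotheses of Theorem \ref{thm:bbfs}. Fix $R\in\Y$ and write $\cO=R[x]$.

\begin{definition}
Let $f,g\in\cO\setminus R$ have degrees $j,k$ in $x$, and let $w$ be a degree function that is nonnegative on $R\setminus\{0\}$. We set
$$\pr fg_w=\frac1{jk}\,w\big(\Res_x(f(x+t),g(x))\big).$$
We write $\pr fg_y$ when $w=\delta_y$, and $\pr fg_A$ when $w$ is the total degree in a coordinate system $A$ of $R$.
\end{definition}

If $f=a\prod(x-\alpha_i)$ and $g=b\prod(x-\beta_l)$, Gauss's lemma gives
\begin{equation}\label{eq:pairing}
\pr fg_w=\frac{w(a)}j+\frac{w(b)}k+\frac1{jk}\sum_{i,l}w^+(\alpha_i-\beta_l).
\end{equation}
Thus the pairing is symmetric, does not depend on the choice of $x$, and satisfies the triangle inequality. In particular $\pr ff_w\leq2\pr fg_w$.

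For $S\neq R$, define the {\em height} $\lambda_S(R)$ as the minimum of $\max(\delta_S(y),\delta_S(z))$ over all coordinate systems $(y,z)$ of $R$. It is a positive integer.

\begin{lemma}\label{lem:small}
For each $S\neq R$ there is a variable $y$ of $R$ such that $\pr fg_y\leq36$ for all $f,g\in\cO\setminus R$ with $\delta_S(f),\delta_S(g)\leq\lambda_S(R)$.
\end{lemma}
\begin{proof}
Put $v=\delta_S$ and $\lambda=\lambda_S(R)$. Choose $(y,z)$ with $v(y)\leq v(z)=\lambda$ and, subject to this, with $v(y)$ minimal. Computing in coordinates adapted to $S$, we see that the degree $v$ of a Jacobian determinant is at most the sum of the degrees of its three arguments. Apply this to $(y,z,f)$, and to $(y,h,g_0)$ with $h\in R$ and $g_0\in S\setminus R$. We obtain
\begin{equation}\label{eq:derivative}
v(\partial_xf)\leq v(f)+2\lambda,\qquad v(\partial_zh)\leq v(h)+v(y).
\end{equation}

We claim that $\lambda\delta_y(h)\leq6v(h)$ for nonzero $h\in R$. The argument is the differentiation proof of the Shestakov--Umirbaev inequality \cite{SU,Ven}. The claim is clear if $v(y)=0$. Otherwise write $\lambda/v(y)=q/p$ in lowest terms, and give $y,z$ the weights $v(y),\lambda$. Let $H$ be the top form of $h$, of weight $D\geq\lambda\delta_y(h)$, and let $\bar y,\bar z$ be the $v$-leading terms of $y,z$. If $H(\bar y,\bar z)\neq0$, then $v(h)=D$.

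If $H(\bar y,\bar z)=0$, exactly one irreducible factor $z^p-cy^q$ of $H$ vanishes at $(\bar y,\bar z)$. Our choice of $(y,z)$ excludes $p=1$, so $p\geq2$ and $q\geq3$. This factor has some multiplicity $e\leq D/(p\lambda)$, and $\partial_z^eH$ does not vanish at $(\bar y,\bar z)$. Hence $v(\partial_z^eh)=D-e\lambda$, and \eqref{eq:derivative} gives
$$v(h)\geq D-e(\lambda+v(y))\geq D\left(1-\tfrac1p-\tfrac1q\right)\geq D/6.$$
This proves the claim.

By Taylor's formula and \eqref{eq:derivative},
$$v(a)+\sum_iv^+(x-\alpha_i)=v(f(x+t))\leq v(f)+2j\lambda\leq3j\lambda,$$
and similarly for $g$. As $v^+(\alpha_i-\beta_l)\leq v^+(x-\alpha_i)+v^+(x-\beta_l)$, we get $\pr fg_v\leq6\lambda$. Now apply the claim to the coefficients of the resultant.
\end{proof}

\begin{definition}
Let $\cC_R$ be the graph with vertex set $\cO\setminus R$ in which distinct $f,g$ are adjacent if $\pr fg_y\leq36$ for some variable $y$ of $R$. For $S,T\neq R$, let $d_R(S,T)\in[0,\infty]$ be the diameter of $(S\cup T)\setminus R$ in $\cC_R$.
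\end{definition}

\begin{theorem}\label{thm:graph}
There is a $G$-invariant graph $\Gamma$ on $\Y$, with standard paths as in Theorem \ref{thm:bbfs}, such that:
\begin{enumerate}
\item $\K[x_1,x_2]$ and $\K[x_2,x_3]$ are adjacent;
\item if $S,T$ are the neighbors of $R$ on an embedded cycle of length at most $9$, then $d_R(S,T)\leq700$;
\item each triangle of standard paths is freely homotopic in $\Gamma$ to a closed path of length at most $9$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{lem:small} gives $d_R(S,S)\leq1$. For distinct $R,S,T$ it also gives
\begin{equation}\label{eq:behrstock}
\lambda_T(S)\leq\lambda_T(R)\quad\Longrightarrow\quad d_R(S,T)\leq2.
\end{equation}
Indeed, one member of a coordinate system realizing $\lambda_T(S)$ lies outside $R$, and it is within distance $1$ of every element of $(S\cup T)\setminus R$. Consequently one of $d_R(S,T)$ and $d_S(R,T)$ is at most $2$.

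Now fix $S,T$ and suppose $d_R(S,T)>4$. By \eqref{eq:behrstock}, $\lambda_S(R)<\lambda_S(T)$ and $\lambda_T(R)<\lambda_T(S)$. If $R'\neq R$ had the same two heights as $R$, then \eqref{eq:behrstock} would give $d_R(S,T)\leq d_R(S,R')+d_R(R',T)\leq4$. So there are only finitely many such $R$.

We may therefore apply Theorem \ref{thm:bbfs} to the sets $S\setminus R$, with the path metric of $\cC_R$ truncated at $1000$. The two rings in (1) have height $1$ relative to each other, so \eqref{eq:behrstock} shows that they are adjacent. In (2), $S$ and $T$ are joined by at most seven edges avoiding $R$. For (3), if two sides share a vertex other than their common corner, cancel the common subpath to get a shorter standard triangle. When this is no longer possible, each side has at most three edges.
\end{proof}

\section{Thin functions}\label{sec:thin}

We next bound distances in $\cC_R$ from below. We first turn a path into a sum of rational functions of a simple kind, and then find polynomials that are not short sums of such functions.

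\begin{definition}
An element of the fraction field of $R$ is {\em thin along $y$} if it is a quotient of two polynomials with $\delta_y\leq700$. It is {\em thin} if this holds for some variable $y$. We call $s=ax-b$, with $a,b\in R$ and $a\neq0$, a {\em section}, and $b/a$ its {\em root}.
\end{definition}

For sections $s,s'$ the resultant defining the pairing is $\pm(aa't+ab'-a'b)$. So the difference of their roots is thin if $\pr s{s'}_y\leq700$, and is constant if $\pr s{s'}_A<1$.

\begin{lemma}\label{lem:section}
For every $f\in\cO\setminus R$ and every coordinate system $A=(y,z)$ of $R$ there is a section $s$ with
$$\pr fs_A\leq4\pr ff_A,\qquad \pr fs_y\leq4\pr ff_y+1,\qquad \pr fs_z\leq4\pr ff_z+1.$$
\end{lemma}
\begin{proof}
Let $j=\deg_xf$, and let $w$ be one of the three degree functions in the statement. For a root $\alpha$ of $f$, define $v\big(\sum c_i(x-\alpha)^i\big)=\max w(c_i)$. If $g=b\prod(x-\beta_l)\in\cO$, then $v(g)=w(b)+\sum w^+(\alpha-\beta_l)\geq0$. By averaging in \eqref{eq:pairing}, we can choose $\alpha$ so that, for every section $s$,
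\begin{equation}\label{eq:average}
v(f)/j\leq\pr ff_w,\qquad \pr fs_w\leq v(f)/j+v(s).
\end{equation}

The field $\K(y,z,x,\alpha)$ is finite over both $\K(y,z,x)$ and $\K(y,z,x-\alpha)$. On the latter, $v$ is monomial with weights $w(y),w(z),0$. Hence on the former $v=-c\ord_E$, for some $c>0$ and some prime divisor $E$ at infinity. Put $\omega=dy\wedge dz\wedge dx=dy\wedge dz\wedge d(x-\alpha)$. Then
\begin{equation}\label{eq:discrepancy}
-c(\ord_E\omega+1)=w(y)+w(z),
\end{equation}
because this holds for the monomial degree function, and the left side is unchanged in finite extensions by the ramification formula.

Choose a smooth projective compactification $X$ of $\A^3$, with simple normal crossing boundary containing the three divisors $E$, on which $f\colon X\to\IP^1$ and $[1:y:z]\colon X\to\IP^2$ are morphisms. Let $D$ and $L$ be the pullbacks of the point and the line at infinity, and set $B=\frac3jD+\frac1{j^2}L$. This divisor is nef, and it is big because $D\cdot L^2=j>0$.

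A general fiber $C\cong\IP^1$ over $\IP^2$ is the intersection of two members of $|L|$. Kawamata--Viehweg vanishing for $B$ and $B+L$, together with the Koszul resolution of $C$, shows that
$$H^0(X,K_X+\lceil B\rceil+2L)\longrightarrow H^0(C,K_C+3\cdot\infty)$$
is surjective. Here we use that $B$ has coefficient $3$ along $x=\infty$, the only boundary component dominating $\IP^2$. Lift $x\,dx$ to a form $s\omega$. Then $s\in\cO$ has degree exactly one in $x$.

The pole order of $s\omega$ along $E$ is less than one plus the coefficient of $E$ in $B+2L$. The coefficients of $E$ in $D$ and $L$ are $v(f)/c$ and $1/c$. So \eqref{eq:discrepancy} gives
$$v(s)+w(y)+w(z)<3v(f)/j+2+j^{-2}.$$
With \eqref{eq:average}, this yields $\pr fs_w<4\pr ff_w+2-w(y)-w(z)+j^{-2}$. All terms lie in $j^{-2}\mathbb Z$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:transport}
Suppose $\pr ff_y\leq72$ and $\pr ff_{y'}\leq72$. Then there are sections $s,s'$ with $\pr fs_y\leq289$ and $\pr f{s'}_{y'}\leq289$ whose roots differ by a sum of at most $40$ thin functions.
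\end{lemma}
\begin{proof}
If $\K[y]=\K[y']$, take $s=s'$ from Lemma \ref{lem:section}. Otherwise take a shortest sequence $y=y_0,\ldots,y_N=y'$ in which each $A_k=(y_{k-1},y_k)$ is a coordinate system. Then $y_{k+1}=c_ky_{k-1}+P_k(y_k)$, with $c_k\in\K^*$ and $p_k=\deg P_k\geq2$. For $0<k<N$ put $l_k=(p_1\cdots p_k)^{-1}$ and $r_k=(p_k\cdots p_{N-1})^{-1}$.

Consider a place of an irreducible plane curve, and let $a_k\geq0$ be the pole order of $y_k$ there. Then $p_ka_k\leq\max(a_{k-1},a_{k+1})$. If $a_k>0$, we can iterate this in the direction of the larger neighbor, so $a_k\leq l_ka_0+r_ka_N$. The total number of poles of $y_k$ on the curve is the value of $\delta_{y_k}$ on its equation. Summing over the factors of the resultant, with $t$ specialized to a general constant, we find
\begin{equation}\label{eq:decay}
\pr ff_{y_k}\leq72(l_k+r_k)\leq72 .
\end{equation}

Let $s_k$ be the section that Lemma \ref{lem:section} attaches to $A_k$, and take $s=s_1$ and $s'=s_N$. By \eqref{eq:decay}, $\pr{s_k}{s_{k+1}}_{y_k}\leq578$, so consecutive roots differ by thin functions. It suffices to show that all but $37$ of these differences are constant.

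Let $13\leq k\leq N-13$; this omits at most $24$ indices. A total degree is at most the sum of the partial degrees, so $\pr ff_{A_k}\leq144(l_{k-1}+r_k)$, and likewise for $A_{k+1}$. Degree in $A_k$ is at most $p_k$ times degree in $A_{k+1}$. Hence
$$\pr{s_k}{s_{k+1}}_{A_k}\leq4\pr ff_{A_k}+4p_k\pr ff_{A_{k+1}}\leq576\,(2l_{k-1}+r_k+p_kr_{k+1}).$$
This is less than $1$ if $p_kr_{k+1}\leq2^{-12}$, and the $k$th difference is then constant. By symmetry it is also constant if $p_kl_{k-1}\leq2^{-12}$. If both conditions fail at two indices $k<k'$, then $p_k>2^{k'-k-13}p_{k'}$ and $p_{k'}>2^{k'-k-13}p_k$. So $k'-k\leq12$, and there are at most $13$ such indices.
\end{proof}

\begin{corollary}\label{cor:path}
If two sections are joined by a path of length $\ell$ in $\cC_R$, their roots differ by a sum of at most $41\ell$ thin functions.
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:transport} at each interior vertex, using the variables that define its two edges. The two sections so attached to the ends of an edge have pairing at most $289+36+289\leq700$ with respect to its variable.
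\end{proof}

To study sums of thin functions we use a part of the valuative tree of \cite{FJ}. For a coordinate system $(y,z)$ of $R$ and an integer $p\geq1$, let $w_{y,z,p}$ be the degree function with weights $1,p$. Let $\mathbb T$ be the graph with these vertices and with edges joining $w_{y,z,p}$ to $w_{y,z,p+1}$. The vertices with a fixed pencil $\K[y]$ form a tree. These trees meet at the vertices with $p=1$ in the pattern of the Jung--van der Kulk tree, so $\mathbb T$ is a tree. Letting $p\to\infty$ defines the {\em end of $y$}.

The edges leaving $w_{y,z,p}$ correspond to the irreducible weighted forms $y$ and $z+cy^p$, $c\in\K$. For $p\geq2$ they lead to $w_{y,z,p+1}$ and $w_{y,z+cy^p,p-1}$ respectively. For $p=1$ the edge of a linear form leads toward the end of that form.

Let $u\in R$ have top form $y^a\prod_c(z+cy^p)^{b_c}$ at this vertex, up to a scalar. Define its {\em mass} $\mu_e(u)$ to be $a/p$ on the edge $e$ of $y$, and $b_c$ on the edge of $z+cy^p$. The total mass at the vertex is $w_{y,z,p}(u)/p$. We extend $\mu_e$ to fractions additively, and write $\bar e$ for the reverse of $e$. For nonzero $u\in R$ we have:
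\begin{itemize}
\item[(M1)] at the terminal vertex of $e$, the total mass on edges other than $\bar e$ is at most $\mu_e(u)$;
\item[(M2)] at any vertex, the total mass on edges pointing away from the end of $y$ is at most $\delta_y(u)$.
\end{itemize}
To see (M1), note that if $y^az^b$ and $y^{a'}z^{b'}$ occur in the top forms for $p$ and $p+1$ respectively, then $a'\leq a$ and $b\leq b'$. Property (M2) is clear at the vertices $w_{y,z,p}$, and spreads to the others by (M1).

\begin{lemma}\label{lem:mass}
For each $k$ there is an integer $B(k)$ with the following property. Let $\sum h_i=0$ be a relation with at most $k$ terms, where $h_i$ is thin along $y_i$. For an oriented edge $e$, let $h^e$ be the sum of those $h_i$ for which the end of $y_i$ lies behind $e$. If $h^e\neq0$, its reduced numerator has mass at most $B(k)$ on $e$.
\end{lemma}
\begin{proof}
We use a Wronskian estimate, as in \cite{BM}. Let $H_1,\ldots,H_r\in\K(t)$ be linearly independent, with zeros and poles in a finite set $\Xi\subset\IP^1$, and put $\rho=\binom r2$. Then at every point $\xi$,
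\begin{equation}\label{eq:wronskian}
\ord_\xi(H_1+\cdots+H_r)\leq\ord_\xi H_1+\rho(|\Xi|+1).
\end{equation}
Indeed, let $W$ be the Wronskian. The nonzero differential $W\,dt^{\rho}/\prod H_\nu$ has poles only in $\Xi$, of order at most $\rho$, so its order at $\xi$ is at most $\rho|\Xi|$. Replacing $H_1$ by the sum does not change $W$, so this order is at least $\ord_\xi(\sum H_\nu/H_1)-\rho$.

Below, $O(1)$ denotes a quantity bounded in terms of $k$. Since $h^e=-h^{\bar e}$, the reduced denominator of $h^e$ divides both the product of the denominators behind $e$ and the product of those ahead of $e$. By (M2), its total mass at either endpoint of $e$ is at most $700k$.

We induct on the number of terms behind $e$. If they all have the same end, (M2) suffices. Otherwise go backwards from $e$ to the first vertex $w=w_{y,z,p}$ at which their ends separate. By (M1) we may assume that $e$ starts at $w$. Then $h^e$ is a sum of nonzero functions $f_\nu=h^{\bar e_\nu}$, each with fewer terms, where the $e_\nu$ are distinct edges from $w$ other than $e$. Induction, (M1) and the bound on denominators show that
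$$\sum_{e'\neq e_\nu}|\mu_{e'}(f_\nu)|=O(1),$$
the sum being over edges from $w$.

Let $D=\max w(f_\nu)$. Write the top forms of the $f_\nu$ of degree $D$ as $y^DH_\nu(t)$, with $t=z/y^p$. The edges from $w$ are the points of the $t$-line, and masses equal orders of vanishing, apart from a shift by $D/p$ at $t=\infty$. In particular the $H_\nu$ have $O(1)$ distinct zeros and poles.

If the $H_\nu$ are linearly independent, \eqref{eq:wronskian} gives $\mu_e(h^e)\leq O(1)$, and the bound on denominators finishes the proof. Otherwise some $H_\nu$ is a combination, with nonzero coefficients, of independent ones among the others. Then \eqref{eq:wronskian} at $e_\nu$ gives $\mu_{e_\nu}(f_\nu)\leq O(1)$, whence $D/p\leq O(1)$. The numerator of $h^e$ has total mass at most $D/p+700k$ at $w$, and we are again done.
\end{proof}

\begin{theorem}\label{thm:independent}
For every $k\geq1$ there are $Q_1,\ldots,Q_5\in\Q[x_1,x_2]$ with the following property. If $1\leq r\leq k$, if the pairs $(g_l,i_l)\in\GA_2(\K)\times\{1,\ldots,5\}$ are distinct, and if $c_l\in\K^*$, then $\sum_{l=1}^rc_l\,g_l(Q_{i_l})$ is not a sum of at most $k$ thin functions. Moreover the $Q_i$ have a common degree $q>3$, and each contains the monomial $x_1^q$.
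\end{theorem}
\begin{proof}
Let $B=B(5k^2+k)\geq1$ and $d=B+k$, and put
$$P(t)=\sum_{i,i'=1}^kt^{id+i'(kd+1)}.$$
We first show that a nontrivial combination $\sum c_lP(a_lt+b_l)$, over at most $k$ distinct pairs $(a_l,b_l)$ with $a_l\neq0$, has degree greater than $B$. Suppose not. An exponent $e$ of $P$ contributes $\sum_\beta C_{\beta,e}(t+\beta)^e$, where $C_{\beta,e}=\sum_{b_l/a_l=\beta}c_la_l^e$. The exponents exceed $d$ and are at least $d$ apart. Taking them in decreasing order, we see that the top $k$ coefficients of each contribution vanish, so all $C_{\beta,e}=0$ by Vandermonde's determinant. For fixed $\beta$ the pairs $(a_l^d,a_l^{kd+1})$ are distinct, and two more Vandermonde arguments give $c_l=0$ for all $l$.

Choose disjoint sets $\Lambda_1,\ldots,\Lambda_5\subset\Q$ of size $5k$ so that no nontrivial projective transformation maps five points of their union into their union. A general choice will do, as five general points of $\IP^1$ have no symmetry. Put
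$$Q_i=\sum_{c\in\Lambda_i}P(x_1+cx_2).$$
The last assertion of the theorem is clear. If the first fails, we may assume $g_1=\id$, and expanding the $Q_i$ gives a relation among at most $5k^2+k$ thin functions. Let $w=w_{x_1,x_2,1}$, and let $e_c$ be the edge of $x_1+cx_2$ at $w$. We discard some values $c\in\Lambda_{i_1}$.
\begin{itemize}
\item Each of the given thin functions has its end beyond at most one $e_c$. Discard that $c$.
\item If $g_l$ is not affine, the ends of the terms of $g_l(Q_{i_l})$ all lie in the component of $\mathbb T\setminus\{w\}$ containing $g_lw$. Discard the corresponding $c$, if any.
\item If $g_l$ is affine with nonscalar linear part, those ends lie beyond at most four of the $e_c$. Discard these values.
\item If $l>1$ and $g_l$ is affine with scalar linear part, its terms have ends beyond the $e_c$ only when $i_l=i_1$. In that case $g_l\neq\id$, so it fixes $x_1+cx_2$ for at most one $c$. Discard it.
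\end{itemize}
At most $k+4(k-1)$ values are discarded, so some $c$ remains. Put $\ell=x_1+cx_2$. The terms beyond $e_c$ are $c_1P(\ell)$ and fewer than $k$ multiples of polynomials $P(a\ell+b)$ with $(a,b)\neq(1,0)$. Their sum is thus a polynomial in $\ell$ of degree greater than $B$. This degree is its mass on $e_c$, contradicting Lemma \ref{lem:mass}.
\end{proof}

\section{Main Results}\label{sec:main}

We begin with the positive result. The iterated commutators are those of Lewis \cite{Lewis}, with nilpotency replacing his induction on degrees.

\begin{proof}[Proof of Theorem \ref{thm:four}]
Since $\GL_n(\K)$ normalizes $\SLIN_n(\K)$, we may conjugate $\phi$ in $\GA_n(\K)$. So assume $\phi=\pi_1\alpha_1\cdots\pi_4\alpha_4$ with $\pi_2$ triangular. The group $Z=\{\epsilon_c:c\in\K\}$ is normalized by $\PA_n(\K)$. As $\K$ is infinite, its ring of invariants is $\K[x_1,\ldots,x_{n-1}]$, so its centralizer lies in $\PA_n(\K)$.

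Put $g_1=\id$ and $g_{i+1}=g_i\pi_i\alpha_i$, and let $Z_i=g_iZg_i^{-1}$ and $\Pi_i=g_i\PA_n(\K)g_i^{-1}$. Then $Z_5=\phi Z_1\phi^{-1}$, and
$$g_i^{-1}Z_{i-1}g_i\subset\Tr_n(\K),\qquad g_i^{-1}Z_{i+1}g_i\subset\pi_i\Tr_n(\K)\pi_i^{-1}.$$
Thus $Z_3,Z_5\subset\Pi_4$. Also, the group $U$ generated by $Z_1$ and $Z_3$ is conjugate to one generated by unitriangular automorphisms of bounded degree. For rapidly increasing weights these add only terms of lower weight to each $x_i$. So $U$ has a faithful finite-dimensional unitriangular representation, and is nilpotent.

Suppose $\phi$ is not normally co-tame. By Lemma \ref{lem:parabolic}, $N(\phi)$ meets each $\Pi_i$ trivially. Consider pairs $(u,u')\in U\times\Pi_4$ with $\id\neq u^{-1}u'\in N(\phi)$. Since $\phi$ does not centralize $Z_1$, there is such a pair of the form $(u,\phi u\phi^{-1})$. Given any such pair, some $z\in Z_3$ fails to commute with $u^{-1}u'$, and then $(uzu^{-1}z^{-1},u'zu'^{-1}z^{-1})$ is another. By nilpotency we eventually reach $u=\id$. Then $\id\neq u'\in N(\phi)\cap\Pi_4$, a contradiction.
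\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In view of Theorem \ref{thm:four} it remains to construct $\phi$, and we may assume $\K$ algebraically closed. Take $Q_1,\ldots,Q_5$ from Theorem \ref{thm:independent} with $k=10^9$, and define
$$\tau_i=(x_1,\;x_2+x_1^3,\;x_3+Q_i),\qquad\sigma=(x_3,-x_2,x_1),\qquad\phi=\tau_1\sigma\tau_2\sigma\cdots\tau_5\sigma.$$
Read the index of $\tau_i$ modulo $5$, and define $g_i$ for $i\in\mathbb Z$ by $g_1=\id$ and $g_{i+1}=g_i\tau_i\sigma$. Then $g_{i+5}=\phi g_i$. By induction on $i\geq2$, the polynomial $g_i(x_1)$ has degree $q^{i-1}$, larger than those of $g_i(x_2)$ and $g_i(x_3)$. In particular $\phi\neq\id$.

Let $R=\K[x_1,x_2]$, $R'=\K[x_2,x_3]$ and $R_i=g_iR$. Then $R_{i-1}=g_iR'$ and $R_{i+1}=g_i\tau_iR'$. So $(R_i)$ is a path in $\Gamma$ without backtracking, and $\phi$ shifts it by five steps.

The stabilizer of $R$ is $G\cap\PA_3(\K)$. Suppose, for a contradiction, that a nontrivial $\gamma\in N(\phi)$ fixes a vertex of $\Gamma$. Choose $\gamma$ to be a product of the least possible number $F\geq1$ of conjugates of $\phi^{\pm1}$. We may assume that it fixes $R$.

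\begin{claim}\label{cl:diagram}
There is a cell decomposition of the sphere with a marked vertex, $F$ faces called {\em pentagons}, and at most $21F$ further faces called {\em small}, carrying the following structure. Let $\Sigma$ be the complement of the marked vertex and the centers of the pentagons. There is a holonomy homomorphism $\pi_1(\Sigma)\to G$, and an equivariant labeling of the edges of the universal cover by edges of $\Gamma$, such that:
\begin{enumerate}
\item the boundary of a small face reads an embedded cycle of length at most $9$;
\item a pentagon has five sides, and each lift of its boundary reads a path $(gR_i)_i$, with holonomy $g\phi g^{-1}$;
\item the holonomy around the marked vertex is nontrivial and fixes a vertex of $\Gamma$.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of claim]
Let $\tilde\Gamma$ be the universal covering tree of $\Gamma$, and let $\tilde G$ be the extension of $G$ by the deck group that acts on it. Let $\tilde\phi$ be the lift of $\phi$ translating along a lift of $(R_i)$. Call the conjugates of $\tilde\phi^{\pm1}$ {\em long}. Call the deck transformations given by embedded cycles of length at most $9$ {\em short}. By Theorem \ref{thm:graph}(3), a standard triangle gives a product of at most three short elements.

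Lift each $g\in G$ by means of the standard path from $R$ to $gR$. This respects inverses, and respects each product up to one triangle. The lift of $\phi$ differs from $\tilde\phi$ by four triangles. So the lift of $\gamma$, which fixes a vertex, is a product of $F$ long elements and $M\leq3(3F+4F)$ short ones. Among all nontrivial elements of $\tilde G$ that fix a vertex and have such an expression, choose one with $M$ minimal. Since the deck group acts freely, no nontrivial element fixing a vertex can be written with fewer than $F$ long factors.

We now fold as in van Kampen's lemma \cite[Chapter V]{LS}. Represent the product by a plane bouquet of $F+M$ faces on stems. Its graph has universal cover mapping equivariantly to $\tilde\Gamma$, with each face boundary running along the axis of its factor. The holonomy of the outer boundary fixes a vertex, so the lift of that boundary backtracks along two consecutive edges $e,e'$. We cannot have $e'=e$, since the holonomy inverts no edge. If $e'=\bar e$, delete this spur. If the path $ee'$ has distinct endpoints, fold $e$ onto $\bar e'$. Both moves shorten the boundary and preserve the faces and the holonomy.

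Eventually we reach the remaining case, in which $ee'$ is closed and cuts off a subdiagram with at least one face. The holonomy of this subdiagram fixes a vertex. It is nontrivial, since otherwise the subdiagram could be removed. By minimality, the subdiagram contains all the faces. Discard the rest, glue $e$ to $\bar e'$, mark the initial vertex of $e$, and project to $G$ and $\Gamma$.
\end{proof}

Fix the elements $g$ in (2) equivariantly. The corner of a pentagon labeled $gR_i$ then has a {\em frame} $gg_i$ and a {\em type} $i\bmod5$. Direct the sides of each pentagon by increasing $i$, and give the pentagon the sign $+$ or $-$ according as they run counterclockwise or clockwise. Labels and frames are always compared in a local lift. Call a vertex {\em good} if it is unmarked and has valence at most $4000$, and {\em bad} otherwise. The valences sum to at most $5F+9\cdot21F=194F$, so fewer than $F/20$ unmarked vertices are bad.

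\begin{claim}\label{cl:pairs}
The pentagon corners at a good vertex can be grouped in pairs. The two corners in a pair have the same type, opposite signs, and frames $g$ and $\varepsilon g$, where $\varepsilon\neq\id$ fixes pointwise the ring labeling the vertex.
\end{claim}
\begin{proof}[Proof of claim]
We may take the label to be $R$. A corner of frame $g$ and type $i$ has neighbors $gR'$ and $g\tau_iR'$, which contain the sections $g(x_3)$ and $g(x_3+Q_i)$. Their roots differ by $J_g\,g(Q_i)$, where $J_g$ is the Jacobian determinant of $g|_R$.

Go once around the vertex. By Theorem \ref{thm:graph}(2), the sections of consecutive pentagon corners are joined in $\cC_R$ by paths of total length at most $700\cdot4000$. By Corollary \ref{cor:path}, the signed sum $\sum\pm J_g\,g(Q_i)$ over the corners is a sum of fewer than $10^9$ thin functions. By Theorem \ref{thm:independent}, each pair $(g|_R,i)$ therefore occurs equally often with both signs. This gives the pairing.

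If $\varepsilon=\id$ for some pair, join the centers of its two pentagons by an arc through the vertex. A loop around this arc has trivial holonomy. The holonomy around the marked vertex is then a product of $F-2$ conjugates of $\phi^{\pm1}$, contrary to minimality.
\end{proof}

Now erase the small faces, and shrink the pentagons so that they meet only at vertices. At each good vertex where no two pairs are interlaced in the cyclic order, pull the pairs apart, giving each its own vertex. Call these vertices {\em simple}, and the other good vertices {\em crossing}. The components of the complement of the pentagons are the {\em gaps}. Around each vertex, pentagon corners alternate with gap corners.

A gap is {\em ordinary} if it is a disc not containing the marked vertex. The boundary of an ordinary gap reads a closed path in $\Gamma$, so it has at least two sides. The words {\em bigon} and {\em triangle} will refer only to ordinary gaps.

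A side labeled $\{S,T\}$ has the {\em pencil} $S\cap T$. Put $u=x_2+x_1^3$. At a corner with frame $g$, the incoming and outgoing pencils are $g\K[x_2]$ and $g\K[u]$, so paired corners have the same pencils. Call a gap corner a {\em jump} if its two sides have different pencils.

At a simple vertex, each gap corner lies between two incoming or two outgoing sides, and is not a jump. By parity, a triangle cannot have three simple corners. A triangle with two simple corners has no jump, and neither does a bigon.

\begin{claim}\label{cl:pencils}
Suppose that $b$ of the two sides of a pentagon corner at a good vertex lie on bigons whose other ends are simple. Then at least $b+2$ pencils occur at this vertex. In particular, no bigon has two simple ends.
\end{claim}
\begin{proof}[Proof of claim]
Take the frame of the corner to be $\id$, so that its pencils are $\K[x_2]$ and $\K[u]$. Across such a bigon lies a corner with frame $\varepsilon$, where $\varepsilon$ comes from Claim \ref{cl:pairs} at the simple end. Since the bigon closes up, $\varepsilon R=R$.

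For the incoming side, $\varepsilon$ fixes $R'$ pointwise, so $\varepsilon(x_1)=x_1+r(x_2)$ with $r\neq0$. For the outgoing side, $\varepsilon$ fixes $\tau_iR'$ pointwise, so $\varepsilon(x_1)=x_1+s(u)$ with $s\neq0$. We obtain the pencils generated by
$$x_2+(x_1+r(x_2))^3\qquad\text{and}\qquad u-(x_1+s(u))^3$$
respectively. The first polynomial is cubic in $x_1$ with nonzero quadratic term. The second has degree $2$ or at least $9$ in $x_1$. So these pencils differ from each other and from $\K[x_2]$ and $\K[u]$. Finally, only two pencils occur at a simple vertex.
\end{proof}

We now assign angles. The corners of a bigon get $0$. A triangle with two simple corners gets $\pi/2$ at those corners and $0$ at the third. The corners of any other triangle get $\pi/3$, and all remaining gap corners get $\pi/2$. Every jump thus has angle at least $\pi/3$. A pentagon corner gets:
\begin{itemize}
\item at a simple vertex, $\pi$ minus half the sum of the two gap angles there;
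\item at a crossing vertex, $\pi/(p+1)$, where $p\in\{2,3,4\}$ is the smaller of $4$ and the number of pencils there;
\item at a bad vertex, $0$.
\end{itemize}
The curvature of a vertex is $2\pi$ minus the sum of its angles. The curvature of a pentagon or gap of Euler characteristic $\chi$ is $2\pi\chi-\sum(\pi-\text{angle})$. By Euler's formula, the curvatures add up to $4\pi$. Simple vertices have curvature zero, and every gap not containing the marked vertex has curvature at most zero.

\begin{claim}
A crossing vertex has curvature at most zero.
\end{claim}
\begin{proof}[Proof of claim]
Let there be $\nu\geq2$ pairs. If $\nu>p$, the pentagon angles alone add up to at least $2\pi$, so assume $\nu\leq p$. View a small circle around the vertex as the boundary of a polygon, with the pentagon corners as sides and the gap corners as vertices. Glue paired sides, matching their incoming ends. The result is an orientable surface, of positive genus because two pairs are interlaced. It therefore has at most $\nu-1$ vertices.

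Each end of an edge of this surface carries a pencil, and around a vertex the pencil changes only at jumps. So a vertex seeing $a\geq2$ pencils has at least $a$ jumps. Some vertex sees at least two, since $p>\nu-1$. Hence there are at least $p-\nu+2$ jumps, and the angle sum is at least
$$\frac{2\nu\pi}{p+1}+\frac{(p-\nu+2)\pi}3.$$
This is at least $2\pi$ in each of the six cases $2\leq\nu\leq p\leq4$.
\end{proof}

\begin{claim}
A pentagon has curvature at most $-\pi/10$.
\end{claim}
\begin{proof}[Proof of claim]
The exterior angle at a simple corner is the sum of two half gap angles, one along each of its sides. Give each half to that side if its other end is simple, and otherwise to the corner at the other end. By Claim \ref{cl:pencils}, a side with two simple ends does not lie on a bigon, so it receives $\pi/2$.

Consider a nonsimple corner with $j$ simple neighbors, $b$ of them along bigons. By Claim \ref{cl:pencils}, its exterior angle together with what it receives is at least
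$$\pi-\frac{\pi}{b+3}+\frac{(j-b)\pi}6\geq\pi-\frac\pi{j+3}.$$
The sum of the five exterior angles, divided by $\pi$, is therefore bounded below as follows.
$$\begin{array}{l|l}
\text{simple corners}&\text{lower bound}\\\hline
\text{five}&5/2\\
\text{four}&3/2+4/5\\
\text{three, consecutive}&1+2\cdot3/4\\
\text{three, not consecutive}&1/2+2\cdot4/5\\
\text{two, adjacent}&1/2+3\cdot2/3\\
\text{two, not adjacent}&4/5+2\cdot3/4\\
\text{at most one}&4\cdot2/3
\end{array}$$
Every entry is at least $21/10$.
\end{proof}

Positive curvature can only occur at the unmarked bad vertices, and at the marked vertex or the gap containing it. Each of these contributes at most $2\pi$. Hence
$$4\pi\leq2\pi\left(\frac F{20}+1\right)-\frac{\pi F}{10}=2\pi,$$
which is absurd. Thus $N(\phi)\cap\PA_3(\K)=\{\id\}$. In particular $N(\phi)$ does not contain $\epsilon_{x_1}\in\SL_3(\K)$, and $\phi$ is not normally co-tame. Finally, $\phi$ is $m$-triangular for every $m\geq5$.
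\end{proof}

Section \ref{sec:thin} depends on the Jung--van der Kulk tree of the two-variable ring $R$, and we have not found a substitute in more variables. We therefore leave the following unanswered.

\begin{question}\label{q}
For $n\geq4$ and $\K$ of characteristic zero, is there a nontrivial $5$-triangular element of $\SA_n(\K)$ that is not normally co-tame?
\end{question}

\begin{thebibliography}{99}

\bibitem{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, {\em Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015), 1--64.

\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto, {\em Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019), 1--32; numbering as in arXiv:1711.08722.

\bibitem{Blanc} J.~Blanc, {\em Topological simplicity of the group of automorphisms of the affine plane}, arXiv:2411.17143.

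\bibitem{BM} W.~D.~Brownawell and D.~W.~Masser, {\em Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986), 427--434.

\bibitem{Danilov} V.~I.~Danilov, {\em Nonsimplicity of the group of unimodular automorphisms of the affine plane}, Math. Notes 15 (1974), 165--167.

\bibitem{FJ} C.~Favre and M.~Jonsson, {\em Eigenvaluations}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007), 309--349.

\bibitem{FL} J.-P.~Furter and S.~Lamy, {\em Normal subgroup generated by a plane polynomial automorphism}, Transform. Groups 15 (2010), 577--610.

\bibitem{Jung} H.~W.~E.~Jung, {\em \"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. 184 (1942), 161--174.

\bibitem{vdK} W.~van der Kulk, {\em On polynomial rings in two variables}, Nieuw Arch. Wiskunde (3) 1 (1953), 33--41.

\bibitem{LP} S.~Lamy and P.~Przytycki, {\em Acylindrical hyperbolicity of the three-dimensional tame automorphism group}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 367--392.

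\bibitem{Laz} R.~Lazarsfeld, {\em Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem{Lewis} D.~Lewis, {\em Normal subgroups generated by a single polynomial automorphism}, arXiv:1709.04510.

\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, {\em Combinatorial Group Theory}, Springer, 1977.

\bibitem{SU} I.~P.~Shestakov and U.~U.~Umirbaev, {\em Poisson brackets and two-generated subalgebras of rings of polynomials}, J. Amer. Math. Soc. 17 (2004), 181--196.

\bibitem{Ven} S.~V\'en\'ereau, {\em A parachute for the degree of a polynomial in algebraically independent ones}, Math. Ann. 349 (2011), 589--597.

\end{thebibliography}

\end{document}
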